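\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Pb}{\overline{P}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Push}{Push}
\DeclareMathOperator{\wt}{wt}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Undecidability of the Existence of Lagrangian Cobordisms]
{Undecidability of the Existence of Lagrangian Cobordisms in Dimension Four}
\author{Claude}
\date{Autonomous unpublished manuscript}


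\begin{abstract}
A simply connected Stein domain of real dimension four is constructed for which no algorithm can decide whether a Legendrian knot in the boundary bounds an orientable Lagrangian surface. It is also undecidable whether a simply connected Stein surface contains a Lagrangian sphere, and whether two Stein structures on the same simply connected $4$-manifold, homotopic as almost complex structures, are symplectomorphic. The obstruction behind these results shows that Lagrangian spheres remain constrained by a fundamental group after that group has been killed by handles attached along stabilized knots.
\end{abstract}

\maketitle

% ********************
\section{Introduction}
\label{sec:intro}

Constructions and obstructions approach the question of whether a given boundary is spanned by a Lagrangian submanifold from opposite sides, and one may hope that they will meet in a criterion that can be checked. In this paper, we show that in general they cannot, even for Lagrangian surfaces in one fixed simply connected Stein domain.

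% **********
\subsection{Questions and Results}

Sabloff and Traynor \cite{st} asked when two submanifolds in parallel hyperplanes of $\rr^{2n}$ are joined by a Lagrangian cobordism. They answered a question of Eliashberg about $\infty$-shaped curves using capacities that, in simple cases, can be read off from a diagram; see also \cite{datta}. Most later work takes the ends to be Legendrian knots in the boundary of a symplectic $4$-manifold. There are obstructions from classical invariants \cite{chantraine}, generating families \cite{st2}, contact homology \cite{ehk}, and knot Floer homology \cite{blw}. There are elementary constructions \cite{bst, ehk}, as well as cobordisms that go beyond them \cite{casals, drg}; see \cite{survey} for a survey. The basic case is that of an empty lower end, for which criteria have been conjectured in the standard ball \cite{bz, hs}. For general Stein domains, we prove:

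\begin{thm} \label{thm:main}
There is a simply connected Stein domain $W$ of real dimension four such that no algorithm decides whether a Legendrian knot in $\partial W$ bounds an embedded orientable Lagrangian surface in $W$. The same is true if the surface is required to be exact, or to be a disk.
\end{thm}

The theorem follows from a precise translation of the word problem, which also applies to closed Lagrangians.

\begin{thm} \label{thm:word}
Let $Q$ be a finitely presented group. There is a simply connected four-dimensional Stein domain $W$, and an algorithm that assigns to each word $w$ in the generators of $Q$ a Legendrian knot $\Lambda_w \subset \partial W$, such that the following are equivalent:
\begin{enumerate}
\item $w = 1$ in $Q$.
\item $\Lambda_w$ bounds a Lagrangian disk in $W$.
\item $\Lambda_w$ bounds an orientable Lagrangian surface in $W$.
\item The simply connected Stein domain $X_w$, obtained by attaching a handle to $W$ along $\Lambda_w$, contains a Lagrangian sphere.
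\end{enumerate}
\end{thm}

In particular, it is undecidable whether a simply connected Stein surface contains a Lagrangian sphere. Since the trivial words can be listed, it also follows that any effective list of computable obstructions, however long, misses some knot $\Lambda_w$ that bounds no orientable Lagrangian. There is no homotopical obstruction in these examples: for every $w$, the manifold $X_w$ has $c_1 = 0$ and a spherical class of square $-2$.

The same examples show that simply connected Stein surfaces cannot be classified, even when the smooth topology is held fixed.

\begin{thm} \label{thm:stein}
For every finitely presented group $Q$, there is an algorithm that assigns to each word $w$ a compact simply connected $4$-manifold $V_w$ with two Stein structures $J_w$ and $J'_w$ such that:
\begin{enumerate}
\item $J_w$ and $J'_w$ are homotopic as almost complex structures, and their boundaries are contactomorphic.
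\item Their completions are symplectomorphic if and only if $w = 1$ in $Q$.
\end{enumerate}
\end{thm}

The closest earlier results are those of Seidel \cite{seidel:bias} and McLean \cite{mclean}, who proved that the symplectomorphism problem is undecidable for simply connected Stein manifolds of high dimension. In their constructions, a complicated fundamental group is killed by subcritical handles, which symplectic homology does not see. Markov's theorem on $4$-manifolds \cite{markov}, by contrast, needs the fundamental group to be present. Two difficulties are particular to simply connected manifolds of dimension four. First, there is no Whitney trick to turn a proof that $w=1$ into an embedded surface. Second, the handles that kill the fundamental group are critical, and could create new Lagrangians.

The domain $W$ has large second homology, and we make no claim about the standard ball or about the hyperplane slices of \cite{st}.

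% **********
\subsection{The Lifting Framework}

We deal with the first difficulty by working in a surface bundle whose monodromy group is a subgroup of a product of free groups introduced by Mihailova \cite{mihailova}. Each proof that $w=1$ becomes a symplectomorphism of the bundle, so embeddedness is automatic. Mihailova's subgroups were used in a related way by Liberman and Teicher \cite{lt} to study Hurwitz equivalence in braid groups.

For the second difficulty, we kill the fundamental group along stabilized knots and prove the following theorem. Recall that a group is \textbf{locally indicable} if each of its nontrivial finitely generated subgroups surjects onto $\zz$. Free groups and their finite direct products are examples.

\begin{thm}[Lifting] \label{thm:lift}
Let $X$ be obtained from a four-dimensional Stein domain $X^0$ by attaching handles along a Legendrian link $Z$, each of whose components has been stabilized. Suppose that $c_1(X) = 0$. Let $\rho: \pi_1(X^0) \to G$ be a homomorphism to a locally indicable group, and let $\widetilde{X}^0$ be the associated $G$-cover. If $S \subset X$ is a Lagrangian sphere, then:
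\begin{enumerate}
\item The class $[S]$ lies in $H_2(X^0) \subset H_2(X)$.
\item Given a Stein handle decomposition of $X^0$, there is a class in $H_2(\widetilde{X}^0)$ whose projection has, up to sign, the same coefficient as $[S]$ on each $2$-handle.
\end{enumerate}
\end{thm}

The conclusions would be obvious if $S$ lay in $X^0$. The point is that $S$ may run over the new handles, across which the cover need not extend. Handles along stabilized knots serve here as substitutes for the flexible handles of higher dimensions \cite{egl}; their effect on symplectic fillings was studied by Christian and Menke \cite{cm}. The proof combines Seidel's principle that a module with $\Ext^1 = 0$ can be made equivariant \cite{seidel:equiv} with an algebraic version of Howie's towers of infinite cyclic covers \cite{howie}.

In Section~\ref{sec:background}, we recall the facts we need about Stein domains and their algebras. In Section~\ref{sec:construction}, we build $W$ and the knots $\Lambda_w$ and analyze their topology. We prove Theorem~\ref{thm:lift} in Section~\ref{sec:lifting}, and we deduce Theorems~\ref{thm:main} -- \ref{thm:stein} in Section~\ref{sec:apps}.

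% ********************
\section{Background on Stein Domains and Their Algebras}
\label{sec:background}

% **********
\subsection{Handles and Lagrangians}

All Stein domains are connected and of real dimension four, and we regard them as Liouville domains up to homotopy; see \cite{ce}. Surfaces are compact, embedded, and transverse to the boundary. A Lagrangian surface with Legendrian boundary $\Lambda$ can be made tangent to the Liouville field near $\Lambda$. It then closes up with the core of a handle attached along $\Lambda$.

Two pairs, each consisting of a Liouville domain and a Legendrian link, are \textbf{deformation equivalent} if, after a diffeomorphism, they are joined by a smooth family of such pairs. Their completions are then identified by an exact symplectomorphism that is cylindrical at infinity and matches the links. Hence bounding a Lagrangian disk is invariant under deformation equivalence.

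By Gompf \cite{gompf}, a Stein domain is obtained from $\natural (S^1 \times B^3)$ by attaching $2$-handles along a Legendrian link in standard form, that is, along a tangle whose ends are joined across the $1$-handles. The class $c_1$ is represented by the rotation numbers of the components. Such diagrams are the inputs and outputs of our algorithms. A class in $H_2$ is determined by its \textbf{coefficients} on the $2$-handles, which are its intersection numbers with the cocores. A closed connected oriented surface $S$ of genus $g \geq 1$ in a Stein domain satisfies the adjunction inequality \cite{lm}:
\begin{equation} \label{eqn:adjunction}
S \cdot S + |\langle c_1, S \rangle| \leq 2g-2.
\end{equation}
If $S$ is Lagrangian, of any genus $g$, then $S \cdot S = 2g-2$.

% **********
\subsection{Quiver DGAs and Representations}

\begin{defn}
A \textbf{quiver DGA} is the path algebra $\A$ over $\cc$ of a quiver with a finite vertex set $I$ and $\zz$-graded arrows, together with a differential $\partial$ of degree one. We require that $\partial$ vanish on the span $R$ of the vertex idempotents $e_i$, and that the arrows can be well-ordered so that $\partial a$ involves only arrows preceding $a$. A \textbf{representation} of $\A$ is a finite-dimensional left dg module with zero differential. A representation $M$ is \textbf{rigid} if $\Ext^1_\A(M,M) = 0$ in the derived category of dg modules.
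\end{defn}

The next two lemmas are standard.

\begin{lem} \label{lem:minimal}
A dg module over a quiver DGA with finite-dimensional cohomology is quasi-isomorphic to a representation. If the algebra and the module carry an additional $\zz$-grading preserved by the differentials, then so may the representation.
\end{lem}

\begin{proof}
As a complex of $R$-modules, split $M = H^*(M) \oplus C$ with $C$ contractible. The inclusion into $\End(M)$ of the subalgebra of endomorphisms preserving $C$ is a quasi-isomorphism, since its cokernel is $\Hom(C, M/C)$. As $\A$ is cofibrant among DGAs under $R$, the action $\A \to \End(M)$ is homotopic to one that preserves $C$. Homotopic actions give quasi-isomorphic modules, so $M/C$ with the new action is the required representation. With an additional grading, use a homogeneous splitting and finite sums of homogeneous endomorphisms.
\end{proof}

To \textbf{delete} a set of vertices is to divide by the ideal generated by their idempotents. The result is again a quiver DGA.

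\begin{lem} \label{lem:ext}
For a representation $M$, the groups $\Ext^*_\A(M,M)$ are the cohomology of the homotopy fiber of the commutator map
\begin{equation} \label{eqn:der}
\End_R(M) \longrightarrow \Der_R(\A, \End M).
\end{equation}
They do not change if we delete vertices $i$ with $e_iM = 0$.
\end{lem}

\begin{proof}
Let $U$ be the span of the arrows. The exact sequence
\[
0 \to \A \otimes_R U \otimes_R M \to \A \otimes_R M \to M \to 0
\]
gives a semifree resolution of $M$, and applying $\Hom_\A(\cdot, M)$ gives (\ref{eqn:der}). If $e_iM=0$, then every derivation in (\ref{eqn:der}) vanishes on the ideal generated by $e_i$. Thus the complex is the same before and after the deletion.
\end{proof}

% **********
\subsection{The Chekanov--Eliashberg Algebra}

Let $X$ be presented by an oriented link in standard form, and fix a complex trivialization of $TX$. Ekholm and Ng \cite{en} compute the Chekanov--Eliashberg algebra $\A$ of the link. As in \cite{etgu-lekili}, we allow only composable words, specialize the homology variables to signs, and use cohomological degrees. Then $\A$ is a quiver DGA with one vertex for each $2$-handle. We need three of its features.

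\begin{description}
\item[Arrows] There is an arrow for each crossing in the resolved diagram of the tangle. For each $1$-handle, there are also arrows $c^p_{jl}$, where $j$ and $l$ number the strands through the handle, $p \geq 0$, and $j<l$ when $p=0$. The differential of a crossing counts immersed disks in the diagram of the tangle, with corners at crossings and at the $c^0_{jl}$. The differential of $c^p_{jl}$ is a signed sum of the products $c^{q}_{jm}c^{p-q}_{ml}$, together with an idempotent when $p=1$ and $j=l$.

\item[Acyclicity] Let $\epsilon_j = \pm 1$ record the direction of the $j$th strand through a $1$-handle. The degree of $c^p_{jl}$ is odd exactly when $\epsilon_j = \epsilon_l$. The formulas for $\partial c^0$ and $\partial c^1$ say that, in any representation, the matrices $D = (\epsilon_j c^0_{jl})$ and $B = (\epsilon_j c^1_{jl})$ satisfy
\begin{equation} \label{eqn:acyclic}
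D^2 = 0, \qquad DB + BD = \pm 1.
\end{equation}

\item[Zigzags] If the $i$th component has a small zigzag, then $e_i$ is a boundary, as in \cite{chekanov}. Hence $e_iM = 0$ for every representation $M$.
\end{description}

All of the Floer theory that we use is contained in the following statement.

\begin{thm}[Surgery and Generation] \label{thm:floer}
A closed oriented exact Lagrangian $L \subset X$ of Maslov class zero determines a representation $M$ of $\A$ such that $\Ext^*_\A(M,M) \simeq H^*(L; \cc)$. Up to sign, the Euler characteristic $\chi(e_iM)$ is the coefficient of $[L]$ on the $i$th handle.
\end{thm}

Indeed, $\A$ is quasi-isomorphic to the wrapped Floer $A_\infty$ algebra of the cocores \cite{bee, ekholm, el}, and the cocores generate the wrapped Fukaya category \cite{cdgg, gps}. The Floer complex of the cocores with $L$ is therefore an $\A$-module whose derived endomorphisms have cohomology $HF^*(L,L) = H^*(L)$. Its cohomology is finite-dimensional because $L$ is compact, and its Euler characteristics are intersection numbers. Lemma~\ref{lem:minimal} turns it into a representation.

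% ********************
\section{Stein Domains from Group Presentations}
\label{sec:construction}

Fix a presentation $Q = \langle x_1, \ldots, x_n \mid r_1, \ldots, r_m \rangle$. Let $F$ be the free group on $x_1, \ldots, x_n$ and one more letter $s$. To a word $w$ in the $x_i$, associate
\[
v_w = w^{-1} s w s^{-1} \in F.
\]
Let $H \subset F \times F$ be generated by the pairs $(x_i,x_i)$, $(s,s)$, and $(r_j,1)$, which we list as $h_1, \ldots, h_k$. Conjugating the $(r_j,1)$ by diagonal elements gives Mihailova's description \cite{mihailova}:
\begin{equation} \label{eqn:mihailova}
H = \{ (u,v) : u \text{ and } v \text{ have the same image in } Q * \langle s \rangle \}.
\end{equation}

% **********
\subsection{Curves in the Fiber}

Let $P_1$ and $P_2$ be disks with $n+1$ holes. Choose interior points $p_i \in P_i$, and identify $\pi_1(P_i,p_i)$ with $F$. Let $\Pb \subset \cc$ be the boundary connected sum of $P_1$ and $P_2$, and let $\alpha$ be an embedded arc from $p_1$ to $p_2$ that crosses from $P_1$ to $P_2$ once. Using $\alpha$ as a base point, we have $\pi_1(\Pb) = F * F$. Let $\Delta$ be a disk neighborhood of $\alpha$, with boundary $\gamma$. Our fiber $P$ is $\Pb$ with small open disks about $p_1$ and $p_2$ removed from the interior of $\Delta$.

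Since $P$ is obtained by attaching $1$-handles to an annulus around $\gamma$, it has a Liouville form $\lambda_P$ with $\lambda_P|_\gamma = 0$. A simple closed curve $c \subset P$ is \textbf{exact} if $\int_c \lambda_P = 0$.

Dragging $p_1$ and $p_2$ around loops $u, v \in F$ defines a mapping class $\Push(u,v)$ of $(\Pb, p_1, p_2)$, and $\Push$ is an anti-homomorphism. By Moser's argument, each such class is represented by an area-preserving diffeomorphism $\phi$ of $P$ that is the identity near $\partial P$. Because $H_1(P)$ is generated by boundary circles,
\begin{equation} \label{eqn:exact}
\phi^* \lambda_P = \lambda_P + df
\end{equation}
for a function $f$ that is locally constant near $\partial P$. In particular, $\phi(\gamma)$ is exact. Two isotopic curves of this form cut $P$ into pieces of the same areas, so Moser's argument also shows that they are isotopic through exact curves.

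Choose such representatives $\phi_i$ of $\Push(h_i)$, with functions $f_i$ as in (\ref{eqn:exact}), and $\psi_w$ of $\Push(v_w,1)$. Set
\[
\gamma_w = \psi_w(\gamma).
\]
This curve bounds a disk $\Delta_w \subset \Pb$. The disk contains an arc from $p_1$ to $p_2$ that is homotopic in $\Pb$ to the loop $v_w^{-1} \subset P_1$ followed by $\alpha$. For the empty word, written $1$, we take $\gamma_1 = \gamma$.

% **********
\subsection{The Domain and the Knots}
\label{ssec:domain}

Let $\Sigma_0$ be a disk with two holes, bounded by circles $\partial_-$ and $\partial_+$. Attach $k$ bands to its outer boundary to form a planar surface $\Sigma$, and choose a Liouville form $\lambda_\Sigma$. Build a flat bundle $E \to \Sigma$ from $P \times \Sigma_0$ by attaching the product of $P$ with the $i$th band, using the identity at one end and $\phi_i$ at the other.

Let $\lambda_E$ equal $\lambda_P$ over $\Sigma_0$ and $\lambda_P + d(\beta f_i)$ over the $i$th band, where $\beta$ rises from $0$ to $1$ along the band. Put $\lambda = \lambda_E + K \lambda_\Sigma$. In flat charts,
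\[
d\lambda = d\lambda_P + K\, d\lambda_\Sigma.
\]
Near $\partial P \times \Sigma$, the fiber component of the Liouville field is that of $P$. The base component is everywhere that of $\Sigma$ plus a term of size $O(1/K)$. We fix $K$ so large that the field points outward along both faces of $\partial E$. After its corners are rounded, $E$ is a Liouville domain. It is homotopic to a Stein domain, as is any such bundle of bordered surfaces over a bordered surface \cite{lvw}; see also \cite{avdek}.

There is a simpler smooth picture of $E$. Once the holes at $p_1$ and $p_2$ are filled, each $\phi_i$ is isotopic to the identity. These isotopies identify $E$ with the complement in $\Pb \times \Sigma$ of tubular neighborhoods of the graphs of two maps $\sigma_i : \Sigma \to P_i$. The maps $\sigma_i$ are constant over $\Sigma_0$, and
\begin{equation} \label{eqn:sections}
(\sigma_1, \sigma_2)_* \pi_1(\Sigma) = H.
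\end{equation}

On $P \times \partial_\pm$, the contact form is $\lambda_P + d\theta$ for a suitable angular coordinate $\theta$. An exact curve $c$ with $\lambda_P|_c = df$ thus has a Legendrian lift
\[
\Lambda_\pm(c) = \{ (x, \theta) : x \in c,\ \theta = -f(x) \} \subset P \times \partial_\pm.
\]
The lift is smoothly isotopic to a copy of $c$ in a fiber, and its contact framing is the framing given by that fiber.

We next trivialize $TE$. Use the planar framing in the base directions. In the fiber directions, use the planar framing rotated by the angle
\begin{equation} \label{eqn:angle}
E \to S^1, \qquad (x,b) \mapsto \arg (x - \sigma_1(b)).
\end{equation}
Each $\gamma_w$ has turning number one and winds once around $p_1$, so its lifts have rotation number zero.

The group $\pi_1(E)$ is normally generated by loops in a fiber and loops over the boundary circles of $\Sigma$ other than $\partial_+$. We may therefore choose a Legendrian link $Z \subset \partial E$ that lies over $\partial \Sigma \setminus \partial_+$, avoids $\Lambda_-(\gamma)$, and normally generates $\pi_1(E)$. Stabilize it so that each component has rotation number zero and has zigzags of both signs.

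\begin{defn}
Let $W$ be the result of attaching handles to $E$ along $\Lambda_-(\gamma)$ and $Z$, and let $\Lambda_w = \Lambda_+(\gamma_w) \subset \partial W$. Let $X_w^0$ be the result of attaching handles $h_-$ and $h_+$ to $E$ along $\Lambda_-(\gamma)$ and $\Lambda_w$.
\end{defn}

The domain $X_w$ of Theorem~\ref{thm:word} is obtained from $X_w^0$ by attaching handles along $Z$. Both $W$ and $X_w$ are simply connected and have $c_1 = 0$.

\begin{exam} \label{exam:disk}
Let $\delta \subset \Sigma_0$ be an embedded arc from $\partial_-$ to $\partial_+$. Then $\gamma \times \delta$ is a Lagrangian annulus from $\Lambda_-(\gamma)$ to $\Lambda_1$. Adding the core of $h_-$ gives a Lagrangian disk in $W$ bounded by $\Lambda_1$. $\diamond$
\end{exam}

\begin{rem} \label{rem:effective}
The knot $\Lambda_w$ can be drawn by an algorithm. Take $\psi_w$ to be a composition, dictated by the letters of $v_w$, of fixed maps and their inverses, with one map for each generator of $F$. Only finitely many smooth objects are then involved, none depending on $w$: these maps, the curve $\gamma$, the Liouville form, and an identification of $\partial W$ with the boundary of a handlebody in standard form. They arise from explicit functions, or functions subject only to open conditions, by integrating vector fields. They may therefore be chosen computable together with their derivatives. From $w$, one can then compute $\Lambda_w$ to any accuracy and read off the front of a generic perturbation.
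\end{rem}

The boundary alone does not distinguish the knots.

\begin{lem} \label{lem:contacto}
For every $w$, there is a contactomorphism of $\partial W$ taking $\Lambda_1$ to $\Lambda_w$.
\end{lem}

\begin{proof}
Write $\psi_w^*\lambda_P = \lambda_P + df$. The contactomorphism $(x,\theta) \mapsto (\psi_w(x), \theta - f(x))$ of $P \times \partial_+$ takes $\Lambda_1$ to a lift of $\gamma_w$. Near each boundary torus, it is the flow of the Reeb field for a fixed time. Cutting off the contact Hamiltonians of these flows makes it the identity near the boundary, and we extend it by the identity.
\end{proof}

% **********
\subsection{Trivial Words}

\begin{prop} \label{prop:trivial}
If $w = 1$ in $Q$, then $(W, \Lambda_w)$ is deformation equivalent to $(W, \Lambda_1)$. In particular, $\Lambda_w$ bounds a Lagrangian disk.
\end{prop}

\begin{proof}
The idea is to drag the hole $\partial_+$ around the base. By (\ref{eqn:mihailova}), we have $(v_w, 1) \in H$, so some product $\phi$ of the $\phi_i^{\pm 1}$ represents $\Push(v_w,1)$. The exact curves $\phi(\gamma)$ and $\gamma_w$ are isotopic, and hence $\Lambda_+(\phi(\gamma))$ is Legendrian isotopic to $\Lambda_w$.

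Cap off $\partial_+$ with a disk. The flat bundle extends over the cap, and $\phi$ is the holonomy of some loop based there. Drag the cap once around this loop by an isotopy that is fixed near the other boundary circles. This gives a diffeomorphism of $\Sigma$ that is the identity near $\partial \Sigma$, and by Moser's argument we may assume that it preserves $d\lambda_\Sigma$. Parallel transport along the tracks of the isotopy lifts it to an automorphism $\Phi$ of the flat bundle $E$. Then:
\begin{enumerate}
\item $\Phi$ preserves $d\lambda$,
\item $\Phi = \phi \times \mathrm{id}$ over a collar of $\partial_+$, and
\item $\Phi$ is the identity over collars of the other boundary circles.
\end{enumerate}

The forms $\lambda_t = (1-t) \lambda + t\, \Phi^*\lambda$ all have the same differential. Their Liouville fields are convex combinations of outward fields, so they form a Liouville homotopy. The homotopy is constant near $\Lambda_-(\gamma) \cup Z$, so it extends over $W$. On $P \times \partial_+$, the contact form is $\lambda_P + t\,df + d\theta$, with $f$ as in (\ref{eqn:exact}). Thus $\gamma$ has a smooth family of Legendrian lifts. The family starts at $\Lambda_1$, and $\Phi$ carries its last member to $\Lambda_+(\phi(\gamma))$.
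\end{proof}

% **********
\subsection{Nontrivial Words}

For $A \in H_2(X^0_w)$, let $a(A)$ be the coefficient of $A$ on $h_+$.

\begin{lem} \label{lem:form}
The intersection form of $X^0_w$ is $A \cdot A' = -2\, a(A)\, a(A')$.
\end{lem}

\begin{proof}
Both attaching circles have degree one under the map (\ref{eqn:angle}), so the coefficient of $A$ on $h_-$ is $-a(A)$. Now enlarge $E$ to $\Pb \times \Sigma$. The attaching circles become split unknots with framing $-1$, since they bound $\Delta$ and $\Delta_w$ in different fibers. Hence $X^0_w$ embeds in $(\Pb \times \Sigma) \# 2\overline{\cc P}{}^2$. The first summand embeds in $\rr^4$ and so has zero intersection form. Each of the other two contributes $-a(A)a(A')$.
\end{proof}

Classes with $a(A) = 1$ exist for every $w$, since $\gamma$ and $\gamma_w$ are homologous in $P$. The word problem appears only in a cover. Extend the inclusion of $E$ to a map $X^0_w \to \Pb \times \Sigma$ by sending the cores of $h_-$ and $h_+$ to the disks $\Delta$ and $\Delta_w$ over the ends of the arc $\delta$. This gives a homomorphism from $\pi_1(X^0_w)$ to the locally indicable group
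\begin{equation} \label{eqn:G}
G = \pi_1(\Pb \times \Sigma) = (F * F) \times \pi_1(\Sigma),
\end{equation}
where $\alpha \times \delta$ serves as the base point. Let $\widetilde{X}^0_w$ be the associated cover.

\begin{prop} \label{prop:nontrivial}
If $w \neq 1$ in $Q$, then no class in $H_2(\widetilde{X}^0_w)$ projects to a class $A$ with $a(A) = \pm 1$.
\end{prop}

\begin{proof}
We first find a group in which $v_w$ is central and nontrivial. Let $\langle z \rangle$ be a cyclic group of the same order as $w \in Q$. The assignment $w \mapsto wz$, $z \mapsto z$ is an automorphism of $\langle w \rangle \times \langle z \rangle$, so we may form the HNN extension
\[
\widehat{Q} = \bigl\langle Q \times \langle z \rangle,\ s \bigm| s w s^{-1} = wz,\ s z s^{-1} = z \bigr\rangle.
\]
The natural map $F \to \widehat{Q}$ sends $v_w$ to the central element $z \neq 1$. Let $\nu : F * F \to \widehat{Q}$ be this map on each free factor. By (\ref{eqn:mihailova}) and (\ref{eqn:sections}), the homomorphisms $\nu \sigma_{1*}$ and $\nu \sigma_{2*}$ from $\pi_1(\Sigma)$ to $\widehat{Q}$ agree; call them $\mu$. Define a function
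\[
q : G \to \widehat{Q}, \qquad q(x,t) = \nu(x) \mu(t)^{-1}.
\]

In the universal cover of $\Pb \times \Sigma$, let $S_i$ be the lift of the graph of $\sigma_i$ that passes through the base point. Its stabilizer is $\{ (\sigma_{i*}t, t) \}$, and right multiplication by this subgroup does not change $q$. Hence each lift $gS_i$ has a well-defined label $q(g)$.

A lift of $\Delta$ or of $\Delta_w$ meets exactly one lift of each graph, in one positive point. The lifts of $\Delta$ meet the pairs $gS_1$ and $gS_2$, whose labels are equal. The lifts of $\Delta_w$ meet the pairs $g(v_w,1)S_1$ and $gS_2$, where $v_w$ lies in the first free factor. Since $z$ is central, their labels are $q(g)z$ and $q(g)$.

Now take a $2$-cycle in $\widetilde{X}^0_w$, with multiplicities $a_g$ on the lifts of $h_+$ and $b_g$ on the lifts of $h_-$, indexed as above. Its image in the contractible universal cover of $\Pb \times \Sigma$ has intersection number zero with every $gS_i$. Only the disks contribute, since $E$ misses the graphs. Summing these intersection numbers with their labels, first for $i=2$ and then for $i=1$, we obtain two equations in $\zz[\widehat{Q}]$:
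\[
\sum a_g\, q(g) + \sum b_g\, q(g) = 0, \qquad \sum a_g\, q(g)z + \sum b_g\, q(g) = 0.
\]
Thus $\sum a_g\, q(g)$ is unchanged by multiplication by $z$. If $z$ has infinite order, this finite sum vanishes. If $z$ has order $d > 1$, then $d$ divides $\sum a_g$. In neither case is $\sum a_g = \pm 1$.
\end{proof}

% ********************
\section{Lifting Lagrangian Spheres}
\label{sec:lifting}

To prove Theorem~\ref{thm:lift}, we lift the representation of a sphere in place of the sphere itself. The Euler characteristics of the lifted representation will form the required cycle.

% **********
\subsection{Weights on Rigid Representations}

\begin{defn}
A quiver DGA is \textbf{$G$-weighted} if each arrow $a$ has a weight $\wt(a) \in G$, only finitely many weights occur, and $\partial a$ is a combination of paths of weight $\wt(a)$. Here the weight of a path is the ordered product of the weights of its arrows. A representation is \textbf{$G$-weighted} if it has a decomposition $N = \bigoplus_{y \in G} N_y$ into graded $R$-submodules with $a N_y \subset N_{\wt(a) y}$.
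\end{defn}

\begin{prop} \label{prop:tower}
Let $G$ be locally indicable, and let $M$ be a rigid representation of a $G$-weighted quiver DGA $\A$. Then there is a $G$-weighted representation $N$ with $e_iN \simeq e_iM$, as graded vector spaces, for all $i$.
\end{prop}

We begin with the case $G = \zz$, in a stronger form; compare \cite{seidel:equiv}.

\begin{lem} \label{lem:cyclic}
A rigid representation $M$ of a $\zz$-weighted quiver DGA is quasi-isomorphic to a $\zz$-weighted representation.
\end{lem}

\begin{proof}
Let $(\widetilde{M}, d)$ be a semifree resolution of $M$. By prescribing it on a basis, choose a linear operator $\nabla$ of degree zero on $\widetilde{M}$ such that
\begin{equation} \label{eqn:connection}
\nabla (a x) = a (\nabla + n) x
\end{equation}
whenever $a \in \A$ has weight $n$. Since $\partial$ preserves weights, $[d, \nabla]$ is an $\A$-linear cocycle of degree one. By rigidity, it equals $[d, \xi]$ for an $\A$-linear map $\xi$. Replacing $\nabla$ by $\nabla - \xi$, we may assume that $\nabla$ is a chain map.

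For $\zeta \in \cc$, let $\widetilde{M}_\zeta$ be the localization of the complex of $\cc[\nabla]$-modules $\widetilde{M}$ at the ideal $(\nabla - \zeta)$. By (\ref{eqn:connection}), an element of weight $n$ maps $\widetilde{M}_\zeta$ to $\widetilde{M}_{\zeta + n}$. We obtain maps of dg $\A$-modules
\[
\widetilde{M} \longrightarrow \prod_\zeta \widetilde{M}_\zeta \longleftarrow \bigoplus_\zeta \widetilde{M}_\zeta.
\]
Localization is exact, so $H^*(\widetilde{M}_\zeta)$ is the generalized $\zeta$-eigenspace of $\nabla$ on the finite-dimensional space $H^*(\widetilde{M})$. Both maps are therefore quasi-isomorphisms. Give $\widetilde{M}_\zeta$ the weight $\lfloor \operatorname{Re} \zeta \rfloor$, and apply Lemma~\ref{lem:minimal} to the direct sum.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tower}]
By Lemma~\ref{lem:ext}, we may delete the vertices at which $M$ vanishes, so that $|I| \leq \dim M$. The \textbf{type} of an arrow $a = e_i a e_j$ is the triple $(i,j,\wt(a))$. There are finitely many types. We use induction on the pair
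\begin{equation} \label{eqn:complexity}
(\dim M - |I|,\ \text{number of types}),
\end{equation}
ordered lexicographically.

In each connected component of the quiver, choose a root and a spanning tree. Let $g_i \in G$ be the weight of the path in the tree from $i$ to the root, where an arrow traversed backward contributes the inverse of its weight. For an arrow $a = e_i a e_j$, put
\[
\overline{\wt}(a) = g_i^{-1} \wt(a) g_j.
\]
This is trivial on the arrows of the trees. If it is trivial on all arrows, we finish by giving $e_iM$ the weight $g_i$.

Otherwise, the elements $\overline{\wt}(a)$ of some component generate a nontrivial finitely generated subgroup of $G$. Choose a surjection $\varphi$ from this subgroup to $\zz$. Put $n(a) = \varphi(\overline{\wt}(a))$ on that component and $n(a) = 0$ on the others. The sum of $n$ along a path depends only on the ends and the $G$-weight of the path, so $n$ makes $\A$ into a $\zz$-weighted algebra. By Lemma~\ref{lem:cyclic}, we may assume that $M = \bigoplus M_r$ is weighted with respect to $n$.

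Now pass to the part of the associated infinite cyclic cover on which $M$ is supported. Define a quiver with vertex set
\[
I' = \{ (i,r) \in I \times \zz : e_i M_r \neq 0 \}.
\]
For each arrow $a = e_i a e_j$, it has an arrow $a_r = e_{(i, r+n(a))}\, a_r\, e_{(j,r)}$ whenever both of these vertices lie in $I'$. Give $a_r$ the degree and the $G$-weight of $a$. Define $\partial a_r$ by lifting the paths in $\partial a$ and discarding those that leave $I'$. The result is a $G$-weighted quiver DGA $\A'$, and
\begin{equation} \label{eqn:cover-map}
e_i \mapsto \sum_r e_{(i,r)}, \qquad a \mapsto \sum_r a_r
\end{equation}
is a DGA map $\A \to \A'$ that preserves $G$-weights.

The spaces $e_iM_r$ form a representation $M'$ of $\A'$. The complex (\ref{eqn:der}) for $M'$ is the part of the complex for $M$ on which $n$ is zero. This part is a direct summand, so $M'$ is rigid.

It remains to check that (\ref{eqn:complexity}) has decreased. This is clear if $|I'| > |I|$. If $|I'| = |I|$, then each $e_iM$ lies in a single weight $r_i$, and the arrows that survive in $\A'$ are those with $n(a) = r_i - r_j$. This condition depends only on the type. If every arrow survived, then $r_i$ would be constant along each tree and $n$ would vanish identically, contrary to the choice of $\varphi$. So the number of types has dropped.

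By induction, $\A'$ has a $G$-weighted representation with the same graded dimensions as $M'$. Its pullback under (\ref{eqn:cover-map}) is the required $N$.
\end{proof}

% **********
\subsection{Weights on the Chekanov--Eliashberg Algebra}
\label{ssec:weights}

Let $X^0$, $Z$, and $\rho$ be as in Theorem~\ref{thm:lift}. Put the attaching link of $X$ in standard form with a small zigzag on each component of $Z$. This is done by putting the destabilized link in standard form and then restoring the zigzags. Let $\A$ be the Chekanov--Eliashberg algebra, and let $\A^0$ be the result of deleting the vertices of $Z$.

Each $1$-handle, once oriented, gives a generator of $\pi_1(X^0)$. Choose a starting arc of the tangle on each attaching circle of $X^0$. Label every arc of that circle by the image under $\rho$ of the word in the $1$-handles that is read on the way from the start to the arc. The labels are consistent, because the full word is a relation in $\pi_1(X^0)$.

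An arrow of $\A^0$ joins two arcs. If its left and right ends have labels $g$ and $g'$, give it the weight $g (g')^{-1}$. For $c^p_{jl}$, the labels may be read at either foot of the $1$-handle, since crossing the handle multiplies both labels on the right by the same element.

\begin{lem} \label{lem:weighted}
These weights make $\A^0$ a $G$-weighted quiver DGA.
\end{lem}

\begin{proof}
There are finitely many arcs, and hence finitely many weights. In any term of the differential, consecutive arrows are joined either along an arc of the tangle or along a single strand in a $1$-handle. The product of their weights therefore telescopes to the weight of the arrow being differentiated.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
A Lagrangian sphere is exact and has Maslov class zero. Let $M$ be its representation from Theorem~\ref{thm:floer}. The zigzags force $M$ to vanish at the vertices of $Z$, so $[S]$ has coefficient zero on those handles. This proves (1).

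By Lemma~\ref{lem:ext}, $M$ is a representation of $\A^0$ with
\[
\Ext^1_{\A^0}(M,M) = \Ext^1_{\A}(M,M) = H^1(S^2;\cc) = 0.
\]
Let $N$ be the $G$-weighted representation given by Proposition~\ref{prop:tower}. For each $2$-handle $i$ of $X^0$, set
\[
z_i = \sum_{y \in G} \chi(e_i N_y)\, y^{-1} \in \zz[G].
\]
We regard $(z_i)$ as a cellular $2$-chain in $\widetilde{X}^0$. Its projection has coefficients $\chi(e_iM)$, which agree with those of $[S]$ up to sign. It remains to show that it is a cycle.

Fix a $1$-handle, and consider the strands through it that do not belong to $Z$. Suppose that the $j$th lies on the attaching circle $i(j)$ and has label $g_j$ at the initial foot of the handle. The coefficient of this $1$-handle in the boundary of our chain is
\begin{equation} \label{eqn:boundary}
\sum_j \epsilon_j\, z_{i(j)}\, g_j.
\end{equation}
For $y \in G$, consider the space
\[
C_y = \bigoplus_j e_{i(j)} N_{g_j y},
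\]
graded modulo two, with the parity of the $j$th summand reversed when $\epsilon_j = -1$. The coefficient of $y^{-1}$ in (\ref{eqn:boundary}) is $\chi(C_y)$. Since $c^p_{jl}$ has weight $g_j g_l^{-1}$, the matrices $D$ and $B$ act on $C_y$, and they act as odd operators. By (\ref{eqn:acyclic}), the complex $(C_y, D)$ is acyclic. Hence $\chi(C_y) = 0$.
\end{proof}

\begin{exam} \label{exam:torus}
The disk cotangent bundle of $T^2$ is obtained from $T = \natural^2 (S^1 \times B^3)$ by attaching a handle along a knot $\tau$ that passes twice over each $1$-handle and reads the word $xyx^{-1}y^{-1}$ \cite{gompf}. Take $G = \zz^2$. At the first $1$-handle, the two strands have labels $1$ and $y$ and opposite directions. The expression (\ref{eqn:boundary}) is $z_\tau(1-y)$, so a cycle in the cover has $z_\tau = 0$.

Further, (\ref{eqn:acyclic}) shows that the arrow $c = c^0_{12}$, of weight $y^{\pm 1}$, acts invertibly on $e_\tau M$ in every representation $M$. Since $M$ is finite-dimensional, $e_\tau M \neq 0$ forces $c$ to have degree zero. Both conclusions persist in any larger diagram in which the only other strands through these $1$-handles belong to components with zigzags. $\diamond$
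\end{exam}

% ********************
\section{Applications and Extensions}
\label{sec:apps}

% **********
\subsection{Fillings and Spheres}

\begin{proof}[Proof of Theorem~\ref{thm:word}]
We use the domain and knots of Section~\ref{ssec:domain}. Proposition~\ref{prop:trivial} shows that (1) implies (2), and (2) clearly implies (3).

Assume (3). Adding the core of $h_+$ to the component bounded by $\Lambda_w$ gives a closed connected orientable Lagrangian $S \subset X_w$ with coefficient $\pm 1$ on $h_+$. Suppose that it has genus $g \geq 1$. On one component of $Z$, replace a negative zigzag by a positive one. This gives another Stein structure on the same smooth manifold, for which $|\langle c_1, S \rangle|$ is twice the absolute value of the coefficient of $S$ on that handle. Since $S \cdot S = 2g-2$, inequality (\ref{eqn:adjunction}) shows that the coefficient is zero. This applies to every component of $Z$, so $[S] \in H_2(X^0_w)$. Lemma~\ref{lem:form} now gives $S \cdot S = -2$, a contradiction. Hence $S$ is a sphere, and (4) holds.

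Assume (4), and let $S \subset X_w$ be any Lagrangian sphere. By Theorem~\ref{thm:lift}(1), we have $[S] \in H_2(X^0_w)$. Since $S \cdot S = -2$, Lemma~\ref{lem:form} gives $a([S]) = \pm 1$. Apply Theorem~\ref{thm:lift}(2) with the group (\ref{eqn:G}), using a handle decomposition of $E$ followed by $h_-$ and $h_+$. We obtain a class in $H_2(\widetilde{X}^0_w)$ whose projection has coefficient $\pm 1$ on $h_+$. By Proposition~\ref{prop:nontrivial}, $w = 1$ in $Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:word} to a group with unsolvable word problem, which exists by the Novikov--Boone theorem \cite[Chapter IV]{ls}. Since a Lagrangian disk is exact, all three versions of the question have the same answer for $\Lambda_w$.
\end{proof}

% **********
\subsection{Stein Structures on a Fixed Manifold}

For Theorem~\ref{thm:stein}, we mark the handle $h_+$ in two ways that are smoothly identical but symplectically different. We then place the two marks on $X_w$ and $X_1$ in the two possible orders.

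Let $T$ and $\tau$ be as in Example~\ref{exam:torus}. Choose Legendrian knots $Z_1$ and $Z_2$ in $\partial T \setminus \tau$, each running once over one of the two $1$-handles. Arrange that they have zigzags of both signs and have rotation number zero for the standard trivialization of $T^*T^2$. In the boundary of $W \natural T$, replace $\tau$ by its connected sum with a small standard Legendrian meridian of $\Lambda_w$.

Let $U_w$ be the result of attaching handles along $\Lambda_w$, the new $\tau$, $Z_1$, and $Z_2$. Let $U'_w$ be defined in the same way after one negative zigzag on each $Z_i$ has been made positive. We call $U_w$ \textbf{untwisted} and $U'_w$ \textbf{twisted}. They have the same smooth handle diagram and are simply connected. Both have $c_1 = 0$: for $U'_w$, change the trivialization by two full turns along each $1$-handle of $T$, which does not affect the rotation number of $\tau$. Define
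\[
(V_w, J_w) = U_w \natural U'_1, \qquad (V_w, J'_w) = U'_w \natural U_1.
\]

\begin{proof}[Proof of Theorem~\ref{thm:stein}]
The manifold $V_w$ is homotopy equivalent to a simply connected $2$-complex, so almost complex structures compatible with its orientation are classified by $c_1$. Thus $J_w$ and $J'_w$ are homotopic as almost complex structures. Lemma~\ref{lem:contacto} gives contactomorphisms $\partial U_w \simeq \partial U_1$ and $\partial U'_w \simeq \partial U'_1$. This proves (1).

If $w=1$ in $Q$, then by Proposition~\ref{prop:trivial}, $U_w$ is deformation equivalent to $U_1$ and $U'_w$ to $U'_1$. Exchanging the summands gives the required symplectomorphism.

For the converse, consider the following property:
\begin{itemize}
\item[$(*)$] Some Lagrangian sphere has odd intersection number with some closed oriented exact Lagrangian of Maslov class zero.
\end{itemize}
Symplectomorphic completions are exact symplectomorphic \cite[Lemma 11.2]{ce}, and the Maslov class is intrinsic in a simply connected manifold with $c_1=0$. Hence $(*)$ is a symplectic invariant here.

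The structure $J'_w$ has property $(*)$ because $U_1$ does. The sphere comes from Example~\ref{exam:disk}. If the handle along $\Lambda_1$ is omitted, the meridian can be absorbed into $\tau$, so $U_1$ also contains the zero section of $T^*T^2$ as an exact torus of Maslov class zero. The two surfaces have intersection number $\pm 1$, since the meridian links $\Lambda_1$ once.

Suppose now that $w \neq 1$ in $Q$. We show that $J_w$ does not have property $(*)$. Let $V^0$ be obtained by omitting the handles along all copies of $Z$, $Z_1$, and $Z_2$. As a cell complex,
\[
V^0 \simeq X^0_w \vee T^2 \vee X^0_1 \vee T^2.
\]

First, let $S$ be a Lagrangian sphere. Apply Theorem~\ref{thm:lift} to the projection of $\pi_1(V^0)$ onto the fundamental group of each torus. By Example~\ref{exam:torus}, $[S]$ has coefficient zero on both copies of $\tau$. Thus $[S] = A + A'$, with $A \in H_2(X^0_w)$ and $A' \in H_2(X^0_1)$, and Lemma~\ref{lem:form} gives $a(A)^2 + a(A')^2 = 1$. Apply Theorem~\ref{thm:lift} once more, now to the projection onto $\pi_1(X^0_w)$ followed by the map to (\ref{eqn:G}). Collapsing the other wedge summands turns the resulting cycle into one in $\widetilde{X}^0_w$. By Proposition~\ref{prop:nontrivial}, we must have $a(A) = 0$. Then $A$ has coefficient zero on $h_\pm$ and lies in $H_2(E)$, so it pairs trivially with $H_2(X^0_w)$ and with the class of the torus.

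Second, let $L$ be a closed oriented exact Lagrangian of Maslov class zero, with representation $M$. The zigzags show that $[L] \in H_2(V^0)$. We claim that $[L]$ has coefficient zero on the copy of $\tau$ in the twisted summand $U'_1$. Consider the arrow $c$ of Example~\ref{exam:torus} in that summand. For the untwisted trivialization, $c$ has degree zero, because the Lagrangian torus then gives a representation that is nonzero at $\tau$. Changing the trivialization by a class $\kappa \in H^1(V^0)$ changes the degree of $c$ by $\pm 2 \kappa(\wt(c))$. For the twisted trivialization, $c$ therefore has degree $\pm 4$. Hence $e_\tau M = 0$, which proves the claim.

It follows that the part of $[L]$ in the second summand lies in $H_2(X^0_1)$. By Lemma~\ref{lem:form}, the number $S \cdot L = A' \cdot [L]$ is even.
\end{proof}

\begin{rem}
Theorem~\ref{thm:stein} concerns a distinction that smooth topology cannot make. We do not know whether the same is true of Theorem~\ref{thm:word}, that is, whether $X_w$ can contain a smoothly embedded sphere of square $-2$ when $w \neq 1$. If it never does, then the corresponding smooth problem for simply connected $4$-manifolds is undecidable as well.
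\end{rem}

\end{document}
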